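\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{Fluctuations for lattice surface diffusion on a wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study integer-valued interfaces in $(1+1)$ dimensions which evolve by jumps of particles between neighbouring columns, with general local reversible rates. We prove that their equilibrium fluctuations converge, on the time scale $N^4$, to the stochastic Cahn--Hilliard equation with reflection if there is a hard wall, and to the Mullins--Herring equation if there is none. The mobility is given by Spohn's variational formula. The result covers the solid-on-solid and discrete Gaussian models with Metropolis rates at every temperature, as well as non-convex potentials. These dynamics are of non-gradient type, and the main step is a classification of closed forms for moves which conserve both a charge and its dipole moment.
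\end{abstract}

\keywords{Equilibrium fluctuations; surface diffusion; solid-on-solid model; non-gradient system; hard wall}

\maketitle

\section{Introduction}

Surface diffusion is the motion of a crystal surface by atoms hopping along it. We study this motion in $(1+1)$ dimensions, above a hard wall. The interface consists of columns of integer heights $\phi(x)\ge0$, $x=1,\dots,N$, with fixed area $\sum_x\phi(x)=A_N$. Its slopes and its energy are
\[
\eta_x:=\phi(x+1)-\phi(x),\qquad \cH_N(\phi):=\sum_{x=1}^{N-1}V(\eta_x).
\]
We denote by $\bP_N^+$ the probability measure proportional to $e^{-\cH_N}$ on these configurations, and by $\bP_N$ the same measure without the constraint $\phi\geq0$. The potential $V:\Z\to\R$ and the weights $\mu(n):=e^{-V(n)}$ satisfy the following conditions.
\begin{itemize}
\item[(V1)] (normalization) $\mu$ is a probability measure with mean $0$. Its variance is called $q$.
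\item[(V2)] (tails) $\mu([n,\infty))\le C\mu(n)$ and $\mu((-\infty,-n])\le C\mu(-n)$ for all $n\ge0$.
\item[(V3)] (increments) The functions $\exp|V(n\pm1)-V(n)|$ have all moments under $\mu$.
\end{itemize}
After normalization, these hold for $V(n)=\beta|n|^\alpha+V_0(n)$ with $\beta>0$, $\alpha\ge1$ and $V_0$ even and bounded. For $V_0=0$, the cases $\alpha=1$ and $\alpha=2$ are the solid-on-solid and the discrete Gaussian models.

We also write $\mu$ for the product measure on $\Z^\Z$, with expectation $\E$ and norms $\|\cdot\|_p$. The shifts are $\tau_xf(\eta):=f((\eta_{x+y})_y)$. A function is \emph{local} if it depends on finitely many slopes, and \emph{tame} if moreover it has all moments. The jump rates are given by a function $a$ such that
\begin{itemize}
\item[(R)] $a>0$, and both $a$ and $1/a$ are tame.
\end{itemize}
A particle jumps from column $x+1$ to column $x$ at rate $a_x:=\tau_xa$. The opposite jump has the rate imposed by detailed balance, and jumps which would make a height negative are suppressed. For the boundedly many $x$ at which $\tau_xa$ involves missing slopes, $a_x$ is any fixed function of the slopes near that end which satisfies (R). This defines a Markov chain $(\phi_t)_{t\ge0}$, reversible for $\bP_N^+$. The Metropolis, heat-bath and Arrhenius rates all satisfy (R).

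\subsection{The main result}

We rescale a configuration and the dynamics by
\[
\Phi^N(\theta):=\frac{\phi(\lfloor N\theta\rfloor+1)}{\sqrt N},\qquad
\Phi^N_t(\theta):=\frac{\phi_{N^4t}(\lfloor N\theta\rfloor+1)}{\sqrt N},\qquad\theta\in[0,1).
\]
A jump from $x+1$ to $x$ adds the vector $e_x:=\delta_{x-1}-2\delta_x+\delta_{x+1}$ to $\eta$. We set $\nabla_xF(\eta):=F(\eta+e_x)-F(\eta)$ and define the \emph{mobility}
\begin{equation}\label{mob}
m:=\inf_g\ \E\big[a\,(1+\xi_g)^2\big],\qquad \xi_g:=\sum_{x\in\Z}\nabla_0\tau_xg,
\end{equation}
where $g$ runs over the bounded local functions. The limit equation is
\begin{equation}\label{spde}
\left\{\begin{aligned}
&\partial_tu=-m\,\partial_\theta^2\big(q^{-1}\partial_\theta^2u+\zeta\big)+\sqrt{2m}\ \partial_\theta\dot W,\\
&\partial_\theta u=\partial^3_\theta u=0\quad\text{at }\theta=0,1,\qquad u(0,\cdot)=u_0,\\
&u\ge0,\qquad\zeta\ge0,\qquad\textstyle\int u\,d\zeta=0,
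\end{aligned}\right.
\end{equation}
where $\dot W$ is a space-time white noise independent of $u_0$, and $\zeta$ is the reflection measure.

\begin{theorem}\label{main}
Assume {\rm(V1)--(V3)} and {\rm(R)}. Then $0<m<\infty$. Suppose that $A_N/N^{3/2}\to c>0$, that the law of $\phi_0$ has relative entropy with respect to $\bP_N^+$ bounded in $N$, and that $\Phi^N_0\to u_0$ in law in $L^2(0,1)$. Let $u$ solve \eqref{spde}. Then, for all $T>0$ and $h_1,\dots,h_k\in C^1([0,1])$,
\[
\big(\langle\Phi^N_t,h_i\rangle\big)_{i\le k}\ \longrightarrow\ \big(\langle u(t,\cdot),h_i\rangle\big)_{i\le k}\qquad\text{in law in }D([0,T];\R^k).
\]
The same holds without the wall, with $\bP_N$ in place of $\bP_N^+$. In that case $\zeta=0$ and the last line of \eqref{spde} is dropped.
\end{theorem}

In particular the dynamical exponent is $4$. For example, in equilibrium and without the wall, the autocorrelation of the $k$-th cosine mode at time $N^4t$ converges to $\exp(-m(\pi k)^4t/q)$.

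\subsection{A non-gradient dynamics}

This work starts from the paper of Zambotti \cite{Z}, which obtains \eqref{spde}, with $m=1$, from a system of reflected diffusions with convex potential. The proof there applies the stability theorem of \cite{ASZ}. It needs real heights, a log-concave invariant measure and a constant diffusion matrix. None of these is available in the lattice models used to describe crystal surfaces.

For such models Spohn \cite{Sp} predicted a fourth-order macroscopic evolution with a mobility of Green--Kubo type. Krug, Dobbs and Majaniemi \cite{KDM} studied this mobility for solid-on-solid models, and computed it for Arrhenius rates, which have a special algebraic structure. Further formal and numerical work is in \cite{MW,Ka}. The jumps conserve the charge $\sum\eta_x$ and the dipole moment $\sum x\eta_x$, so the same prediction is an instance of the subdiffusion expected in dipole-conserving systems \cite{GLN}.

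The rigorous conservative results that we know concern real heights. Besides \cite{Z}, there are the hydrodynamic limits of Nishikawa \cite{Ni}, for a gradient model, and of Savu \cite{Sa}, for a non-gradient system of diffusions. For non-conservative dynamics on a wall, where the limit is of second order, see \cite{FO,EL,LLTZ,FL}. To our knowledge, Theorem \ref{main} is the first derivation of a fourth-order equation from a non-gradient dynamics with integer heights. It concerns fluctuations only: we do not prove the nonlinear hydrodynamic limit, and, unlike \cite{Z}, we do not treat deterministic initial conditions.

Since Varadhan's work \cite{Va}, see also \cite{KL}, it is known that the central point for a non-gradient system is to classify the stationary closed forms. The classical argument integrates a closed form on an interval of length $L$ and cuts the primitive off by a conditional expectation. A spectral gap of order $L^{-2}$ keeps the boundary terms bounded. Here the gap is at best of order $L^{-4}$, and the same argument gives boundary terms which are too large by a factor $L$.

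We therefore remove the slow part of the primitive before cutting it off. The slow part is defined by conditioning on a noisy observation of the integrated height. This operation comes from Eldan's stochastic localization \cite{El}, and it contracts gradients when the measure is log-concave \cite{KP}. We show that it is bounded on gradients in our discrete setting. The proof combines an approximate integration by parts (Section \ref{currents}), paths of nearly optimal length between configurations (Section \ref{paths}), and a regeneration property of the conditioned chain (Section \ref{smoothing}). No sharp spectral gap estimate is used. In Section \ref{proof} we deduce Theorem \ref{main} by two-scale convergence \cite{Al} and convergence of Dirichlet forms on varying spaces \cite{KS}.

\section{A general decomposition result}\label{general}

Until Section \ref{proof} we work on $(\Z^\Z,\mu)$. A finitely supported $v:\Z\to\Z$ is viewed as a collection of $|v|:=\sum|v_x|$ signed unit charges. Its \emph{class} is the pair $(\sum v_x,\sum xv_x)$, and $v$ is \emph{neutral} if its class is zero. The vectors $e_x$ form a basis of the group of neutral vectors.

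Let $T_vF(\eta):=F(\eta+v)$, and let $T_v^*$ be the adjoint in $L^2(\mu)$. Thus $T_v^*1$ is the density of the law of $\eta+v$, and $T_v^*F=(T_v^*1)\,T_{-v}F$. By (V3) and H\"older's inequality, for $1\le p<p'<\infty$,
\begin{equation}\label{holder}
\|T_vF\|_p+\|T_v^*F\|_p\le C(p,p',|v|)\,\|F\|_{p'}.
\end{equation}
We use this repeatedly. The Arrhenius current of \cite{KDM} is
\[
J_x:=T^*_{\delta_x-\delta_{x+1}}1=\frac{\mu(\eta_x-1)\,\mu(\eta_{x+1}+1)}{\mu(\eta_x)\,\mu(\eta_{x+1})}.
\]
Since $e_x+\delta_x-\delta_{x+1}=\delta_{x-1}-\delta_x$, it satisfies
\begin{equation}\label{J}
\E J_x=1,\qquad T_{e_x}^*J_x=J_{x-1},\qquad\nabla_x^*J_x=J_{x-1}-J_x.
\end{equation}

A family of functions $(\omega_x)_{x\in\Z}$ is \emph{closed} if $\nabla_x\omega_y=\nabla_y\omega_x$ a.s.\ for all $x,y$. A single function $\omega$ is closed if $(\tau_x\omega)$ is closed. Let $\mathcal X$ be the closure in $L^2(a\mu)$ of the space of all $\xi_g$ in \eqref{mob}. By \eqref{J} and independence, $\E[J_0\xi_g]=\sum_x\E[(J_{x-1}-J_x)g]=0$. Hence
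\begin{equation}\label{orth}
\E[J_0\,\xi]=0\quad\text{for all }\xi\in\mathcal X,\qquad\text{and}\qquad \E[J_0^2/a]^{-1}\le m\le\E a,
\end{equation}
the lower bound being the Cauchy--Schwarz inequality. This proves the first assertion of Theorem \ref{main}.

\begin{theorem}\label{closed}
Every closed $\omega\in L^2(a\mu)$ is the sum of a constant and an element of $\mathcal X$. Consequently
\begin{equation}\label{cell}
\E[a\,\omega^2]\ge m\,\E[J_0\,\omega]^2.
\end{equation}
\end{theorem}

The inequality follows from the decomposition, because the constant equals $\E[J_0\omega]$ by \eqref{orth}. The decomposition is proved in the next three sections.

We shall need one classical estimate. Since $\mu$ charges every integer, its characteristic function satisfies $|\hat\mu(t)|\le\exp(-c_0\operatorname{dist}(t,2\pi\Z)^2)$. Considering separately $n|t'|\geq1$ and $n|t'|<1$, we get
\begin{equation}\label{char}
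\prod_{x=1}^n|\hat\mu(t+t'x)|\le\exp\big(-c_1\min(n,\ nt^2+n^3t'^2)\big),\qquad t,t'\in[-\pi,\pi],\ n\geq 2.
\end{equation}
Fourier inversion then gives the local limit theorem for the class of $(\eta_1,\dots,\eta_n)$. In particular, each value of this class has probability at most $Cn^{-2}$. For fixed $A$ and large $n$, each value $(i,j)$ with $|i|\le An^{1/2}$ and $|j|\le An^{3/2}$ has probability at least $c_An^{-2}$.

\section{The microscopic currents}\label{currents}

We begin with a way of moving a few charges without accumulating energy.

\begin{lemma}\label{elem}
Let $v$ be neutral and supported in an interval $I$ of length $d$. There is a path from $0$ to $v$ with steps $\pm e_x$, all of whose vertices $v'$ are supported in $I$ and satisfy $|v'|\le|v|+4$. It consists of at most $|v|d$ rounds, and each $x$ is used at most once in each round.
\end{lemma}

\begin{proof}
Write $v=\sum_{i\le|v|/2}(\delta_{y_i}-\delta_{x_i})$, so that $\sum_i(y_i-x_i)=0$. Start with the $i$-th positive charge at $x_i$. In each round, move one positive charge one step to the right and another one step to the left, both towards their destinations. The increment is a difference of two vectors of the form $\delta_{x+1}-\delta_x$. It is therefore, up to sign, a sum of consecutive $e_x$, and the partial sums have at most four unit charges.
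\end{proof}

A \emph{smeared unit charge} at $x$, of width $w$, is the random vector
\[
v=\pm(\delta_{x+i}+\delta_{x+j}-\delta_{x+i+j}),
\]
where $i,j$ are uniform on $\{w,\dots,2w-1\}$ and independent of each other and of $\eta$. It has the class of $\pm\delta_x$ and is supported in $x+[w,4w)$. Adding it hardly changes $\mu$.

\begin{lemma}\label{smear}
The density $D$ of $\eta+v$ satisfies $\|D-1\|_p\le C_pw^{-1/2}$ and $\E D^p\le1+C_p/w$ for all integers $p\ge2$.
\end{lemma}

\begin{proof}
$D$ is the average of $w^2$ functions $T_v^*1$ with mean one and bounded moments. It depends on at most $3w$ slopes, each of which enters at most $3w$ of these functions. The martingale differences of $D$ are therefore $O(1/w)$ in $L^p$, and Burkholder's inequality gives the first bound. The second follows by expanding $(1+(D-1))^p$.
\end{proof}

A \emph{current} is a family $U=(U_y)_{y\in\Z}$ of functions, finitely many of which are non-zero. We set
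\[
\dv U:=\sum_y\nabla_y^*U_y,\qquad |U|_p:=\sum_y\|U_y\|_p,\qquad(\tau_xU)_y:=\tau_xU_{y-x}.
\]

\begin{lemma}\label{flux}
The following hold for all large $w$ and all $p\ge2$, with constants independent of $w$. All currents and functions involve only sites within distance $Cw$ of the origin.
\begin{enumerate}
\item[(a)] Every centred tame function can be written as $\dv U+R$, with $|U|_p\le Cw^2$ and $\|R\|_p\le Cw^{-1/2}$.
\item[(b)] There is a tame function $f(\eta_0,\eta_1)$ with $\E[f\mid\eta_1]=0$ such that
\[
J_0-1=f-\tau_1f+\dv U^1+R^1,\qquad f=\eta_0/q+\dv U^2+R^2 .
\]
Here only sites $x\ge0$ are involved, $U^i_y=0$ for $y\le0$, $|U^i|_p\le Cw^2$, and
\[
\|R^1\|_p\le Cw^{-24},\qquad\Big\|\sum_x c_x\tau_xR^2\Big\|_p\le Cw^{-1/2}\Big(\sum_xc_x^2\Big)^{1/2}
\]
for all finitely supported real sequences $(c_x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $z_x:=T_{\delta_x}$. Fix a tame $g$ and sites $x_1,\dots,x_K$. Let $\Lambda_i$ be the average of $T_v$ over a positive smeared charge at $x_i$ of width $8^iw$, and let $D_i=\Lambda_i^*1$. By Lemma \ref{elem}, $z_{x_i}-\Lambda_i$ is an average of sums of at most $Cw^2$ operators $\pm T_{v'}\nabla_y$, with $|v'|\le C$ and $y>x_i$. For large $w$, the $\Lambda_i$ act on disjoint sets of slopes, on which $g$ does not depend. All translations commute. Replacing $z_{x_i}$ by $\Lambda_i$, one factor at a time, we obtain from \eqref{holder}
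\begin{equation}\label{replace}
\Big[\prod_{i=1}^K(z_{x_i}-1)\Big]^*g=\dv U+g\prod_{i=1}^K(D_i-1),\qquad|U|_p\le Cw^2.
\end{equation}
The last term is $O(w^{-K/2})$ in $L^p$.

(a) For a centred tame function $h$ of $\eta_0$, put
\[
g(n):=\frac1{\mu(n)}\sum_{k>n}h(k)\mu(k)=-\frac1{\mu(n)}\sum_{k\le n}h(k)\mu(k).
\]
Then $h=(z_0-1)^*g$ and $\E g=\E[\eta_0h]$. By (V2), $|g(n)|$ is at most a constant times the $\mu$-average of $|h|$ over a half-line containing $n$. The maximal inequality gives $\|g\|_p\le C\|h\|_p$. Applying this to the martingale differences of a centred tame function, we write it as a finite sum $\sum_x(z_x-1)^*g_x$ with $g_x$ tame. Now use \eqref{replace} with $K=1$.

(b) Let $P$ and $Q$ be the Taylor polynomials of degree $48$, at $t=1$, of $\log t$ and $(t-1)/\log t$. Define
\[
f:=\big[P(z_0)\,Q(z_0/z_1)\big]^*1.
\]
Since $z_0-1$ divides $P(z_0)$, we have $\E[f\mid\eta_1]=0$. Since $z_0/z_1-z_1/z_2=(z_1/z_2)\nabla_1$, the function $\tau_1f$ differs from $[P(z_1)Q(z_0/z_1)]^*1$ by $\nabla_1^*$ of a tame function. The Laurent polynomial
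\[
z_0/z_1-1-\big(P(z_0)-P(z_1)\big)\,Q(z_0/z_1)
\]
vanishes to order at least $48$ at $(1,1)$. It is therefore a sum of terms, each a multiple of $48$ factors $z_0-1$ or $z_1-1$. The first identity follows from \eqref{replace} with $K=48$.

Next, $P(z_0)Q(z_0/z_1)-(z_0-1)$ vanishes to order two at $(1,1)$. Moreover $h:=(z_0-1)^*1-\eta_0/q$ satisfies $\E h=\E[\eta_0h]=0$. Hence
\[
f-\eta_0/q=(z_0-1)^*g_0+(z_1-1)^*g_1
\]
with \emph{centred} tame functions $g_0,g_1$ of $(\eta_0,\eta_1)$. Apply \eqref{replace} with $K=1$ to both terms. The remainder $R^2$ is $O(w^{-1/2})$ in $L^p$, depends on $(\eta_x)_{x\ge0}$, and has mean zero given $(\eta_x)_{x\ge2}$. Its even translates are reverse martingale differences, and so are its odd translates. Burkholder's inequality concludes the proof.
\end{proof}

For a finitely supported $b:\Z\to\R$, let $b'_x:=b_{x+1}-b_x$ and $\Delta b_x:=b'_x-b'_{x-1}$. Define the current
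\begin{equation}\label{Ub}
U^b_y:=b_yJ_y+\tilde U_y,\qquad\tilde U:=-\sum_xb'_x\,\tau_xU^1-\sum_x\Delta b_x\,\tau_xU^2.
\end{equation}
By \eqref{J}, Lemma \ref{flux}(b) and two summations by parts,
\begin{equation}\label{divUb}
\dv U^b=\frac1q\sum_x\Delta b_x\,\eta_x+\sum_xb'_x\,\tau_xR^1+\sum_x\Delta b_x\,\tau_xR^2.
\end{equation}
This is our substitute for Gaussian integration by parts.

\section{The microscopic paths}\label{paths}

Let $(\omega_x)$ be a closed family. If $\eta'-\eta$ is neutral, let $\Omega(\eta,\eta')$ be the sum of $\omega$ along a path from $\eta$ to $\eta'$. Here a step from $\sigma$ to $\sigma+e_x$ contributes $\omega_x(\sigma)$, and the opposite step contributes $-\omega_x(\sigma)$. For a.e.\ $\eta$ the sum does not depend on the path.

For an interval $B$, let $\cG_B$ be the $\sigma$-field generated by the slopes outside $B$ and the class of $\eta1_B$. Two typical configurations on an interval of length $\rho$ are about $\rho^{5/2}$ steps apart. We show that they can be joined by a path of almost this length, along which the law stays comparable to $\mu$.

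\begin{prop}\label{osc}
Let $1\le p<p'$, $\kappa\in(0,1)$ and $A>0$. Let $B$ be an interval whose length $\rho$ is a large power of $2$. Let $\eta,\eta'$ be conditionally independent samples of $\mu$ given $\cG_B$. There is an event $\mathcal A$ of probability at least $1-C\rho^{-A}$ such that, for every closed family,
\[
\|\Omega(\eta,\eta')1_{\mathcal A}\|_p\le C\rho^{5/2+\kappa}\max_{\operatorname{dist}(x,B)\le\rho^2}\|\omega_x\|_{p'}.
\]
\end{prop}

\begin{proof}
Take $B=\{1,\dots,\rho\}$, and let $\eta''$ be an independent sample of $\mu$. We replace $\eta_y$ by $\eta''_y$ for $y=1,\dots,\rho$ in turn, and store the resulting defect of class to the right of $y$. With $\delta:=\kappa/9$, set
\[
k_j:=2^{j/2}\rho^\delta,\qquad w_j:=\lceil2^{j/2}\rho^{2\delta}\rceil,\qquad d_j:=2^j\lceil\rho^{4\delta}\rceil .
\]

\emph{Storing the defect.} For a dyadic interval $I=(n-2^j,n]\subset B$, let $v_I:=(\eta-\eta'')1_I$. Call $I$ regular if
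\[
\Big|\sum_xv_I(x)\Big|\le k_j,\qquad\Big|\sum_x(x-n)v_I(x)\Big|\le2^jk_j.
\]
By moment bounds, all dyadic intervals are regular with probability at least $1-C\rho^{-A}$.

For regular $I$ we choose at most $Ck_j$ unit charges in $n+[d_j,7d_j/5]$, at mutual distances larger than $4w_j$, whose sum has the class of $v_I$. To do so, first place $|\sum v_I(x)|$ charges of the appropriate sign. The missing dipole moment is $O(k_jd_j)$, so it is a sum of at most $Ck_j$ integers with absolute values in $[d_j/20,d_j/5]$. Realize each of them by a pair of opposite charges. The pairs can be placed one after the other, because $k_jw_j=o(d_j)$. We make this choice as a function of $I$ and the class of $v_I$ only. Smear these charges independently with width $w_j$, and call their sum $S_I$.

The binary expansion of $y$ partitions $\{1,\dots,y\}$ into dyadic intervals of decreasing lengths. Let
\[
\sigma^y:=\eta+\sum_I(S_I-v_I),
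\]
the sum running over these intervals. Then $\sigma^0=\eta$, and $\sigma^y-\eta$ is neutral. If $|I|=2^j$, then $S_I$ is supported in $y+[d_j-2^j,3d_j/2]$. These regions are disjoint and lie to the right of $y$.

\emph{One step.} Let $2^j$ be the largest power of $2$ dividing $y$. To pass from $\sigma^{y-1}$ to $\sigma^y$, we change the slope at $y$, remove the $S_I$ with $|I|<2^j$, and add one $S_I$ with $|I|=2^j$. Thus $\sigma^y-\sigma^{y-1}$ is a sum of at most $Ck_j$ \emph{items}, each a unit charge at $y$ or a smeared unit charge. An item has the class of $\pm\delta_x$ for some $x\in[y,y+2d_j]$. We attach to it the vector $\pm(1,(x-y)/d_j)$.

These planar vectors are bounded and sum to zero. By the Steinitz lemma \cite{GS}, they can be ordered so that all partial sums are bounded by a universal constant. Apply the items in this order. After each item, restore neutrality by at most $C$ auxiliary unit charges in $[y,y+2d_j]$, using none at the start and at the end. The order and the auxiliary charges do not depend on the smearing variables. Successive configurations now differ by a neutral vector with at most $C$ unit charges, and we join them by Lemma \ref{elem}.

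In this way $\Omega(\sigma^{y-1},\sigma^y)$ becomes a sum indexed by the rank of the item, the round, and the site $x\in(y,y+2d_j)$. These indices range over a deterministic set of size $Ck_jd_j^2$. Each term is $0$ or $\pm\omega_x(\sigma)$ for a random configuration $\sigma$. We claim that, for fixed indices,
\begin{equation}\label{term}
\big\|\omega_x(\sigma)\,1_{\{\text{the term is present}\}}\big\|_p\le C\|\omega_x\|_{p'},
\end{equation}
where presence includes the regularity of all dyadic intervals in $\{1,\dots,y\}$.

Condition on $\eta$ and $\eta''$ at the sites $\le y$, and on the smearing variables of the current item. To the right of $y$, the configuration $\sigma$ is then the sum of $\eta$, of a fixed collection of independent smeared charges with disjoint supports, and of at most $C$ fixed unit charges. Since $\sum_ik_i/w_i\le C\rho^{-\delta}\log\rho\le C$, Lemma \ref{smear} and \eqref{holder} show that its conditional density has bounded moments of every order. So, for $p<p''<p'$, the $p$-th power of the left side of \eqref{term} is at most
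\[
C\sum_{n\in\Z}\E\Big[1_{\{\operatorname{dist}(n,[\eta_y\wedge\eta_y'',\,\eta_y\vee\eta_y''])\le C\}}\ \|\omega_x(\sigma_{<y},n,\cdot)\|_{p''}^p\Big].
\]
The part $\sigma_{<y}$ equals $\eta$ on the sites $\le0$ and $\eta''$ on $\{1,\dots,y-1\}$. It has law $\mu$ and is independent of the indicator. By (V2), the indicator has expectation at most $C\sum_{|i|\le C}\mu(n+i)$. Now \eqref{holder} gives \eqref{term}.

\emph{Conclusion.} Each $j$ occurs for at most $\rho2^{-j}$ values of $y$, and
\[
\sum_{j:\,2^j\le\rho}\rho2^{-j}k_jd_j^2\le C\rho^{5/2+9\delta}.
\]
This bounds $\Omega(\eta,\sigma^\rho)$ as required. The configuration $\sigma^\rho$ depends on $\eta$ only through $\cG_B$. So the construction started from $\eta'$, with the same $\eta''$ and the same smearing variables, ends at the same point. Subtracting the two sums proves the proposition.
\end{proof}

\section{The smoothing}\label{smoothing}

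We now prove Theorem \ref{closed}. Fix a closed $\omega\in L^2(a\mu)$ and write $\omega_x=\tau_x\omega$. By (R), $\omega$ belongs to $L^{p}(\mu)$ for every $p<2$. Let $r$ be a large integer, and set
\[
s:=r^4,\qquad L:=r^8,\qquad w:=\lfloor r^{1/8}\rfloor,\qquad\kappa:=10^{-3}.
\]

\subsection{A bounded primitive}

Take an interval $B_0\supset[-4L,4L]$ whose length is a power of $2$ and is $O(L)$. Summing $\omega$ from a base configuration in each class, we obtain $F_0$ with $\nabla_xF_0=\omega_x$ for $|x|<4L$. Subtract from $F_0$ a conditional median given $\cG_{B_0}$. Proposition \ref{osc} with $p=1$ then gives $\mu(|F_0|>L^3)\to0$ as $r\to\infty$. Let $F$ be $F_0$ truncated at $\pm L^3$. Uniformly in $|x|<4L$,
\begin{equation}\label{trunc}
|\nabla_xF|\le\min(|\omega_x|,2L^3),\qquad\E\big[a_x(\nabla_xF-\omega_x)^2\big]\to0.
\end{equation}
By interpolation, there is an exponent $p\in(2,3)$ such that
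\begin{equation}\label{Lp}
\|\nabla_xF\|_p\le Cr^\kappa,\qquad |x|<4L.
\end{equation}
In this section $p$ denotes such an exponent. We decrease it, keeping $p>2$, at each of finitely many uses of H\"older's inequality. We write $X=O_*(\varepsilon)$ if $\|X\|_k\le C_k\varepsilon$ for every finite $k$.

Apply Proposition \ref{osc} to the family $(\nabla_xF)$, using $|F|\le L^3$ outside $\mathcal A$. For every interval $B\subset[-7L/2,7L/2]$ of length at most $Cr^{1+\kappa}$, we get $\|F-\E[F\mid\cG_B]\|_p\le Cr^{5/2+5\kappa}$. Consequently
\begin{equation}\label{local}
\|(F(\eta)-F(\tilde\eta))1_{\mathcal A}\|_p\le Cr^{5/2+5\kappa}
\end{equation}
whenever, on an event $\mathcal A$, the difference $\eta-\tilde\eta$ is neutral and supported in $B$, and the laws of $\eta$ and $\tilde\eta$ restricted to $\mathcal A$ are dominated by $\mu$.

\subsection{The noisy observation}

Choose consecutive \emph{windows} $I_i:=\{ir+2,\dots,(i+1)r+1\}$ which just cover $[-3L,3L]$. Let $\psi$ solve $\Delta\psi=\eta$, and call $n_i:=(\psi_{ir},\psi_{ir+1})$ the $i$-th \emph{node}. We normalize $\psi$ so that the first node is $(0,0)$. Inside the windows, adding $e_x$ to $\eta$ amounts to adding $\delta_x$ to $\psi$.

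Let $Z_x$ be independent standard Gaussian variables, independent of $\eta$. For $x$ in the windows, set
\[
Y_x:=\psi_x+\sqrt s\,Z_x,\qquad W_x:=(Y_x-\psi_x)/s.
\]
Let $\cY$ be generated by $Y$, by the last node, and by the slopes which are not determined by $\psi$ between the first and the last node. We define
\[
\hat F:=\E[F\mid\cY],\qquad\bar F:=\E[\hat F\mid\eta].
\]
The function $\bar F$ is the slow part of $F$. Differentiating Bayes' formula with respect to $Y_x$ gives
\begin{equation}\label{bayes}
\partial_x\hat F=s^{-1}\Cov(F,\psi_x\mid\cY).
\end{equation}

\begin{lemma}\label{regen}
We have $\|F-\bar F\|_p\le CLr^2$. Moreover, let $X=O_*(\varepsilon)$ depend only on $(\eta,W)$ within distance $2r^{1+\kappa}$ of a site $x$ with $|x|\le2L$. Then
\[
\|\Cov(F,X\mid\cY)\|_p\le Cr^{5/2+5\kappa}\,\varepsilon .
\]
\end{lemma}

\begin{proof}
Given $\cY$, the nodes form a Markov chain. We split its kernel in the manner of Nummelin \cite{Nu}.

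\emph{The kernel.} Let $\lambda_i$ be the least-squares affine approximation of $Y$ on $I_i$. Up to a $\cY$-measurable factor, the weight of a transition from $n_i=n$ to $n_{i+1}=n'$ is
\[
k_i(n,n'):=\E_n\Big[\exp\Big\{\sum_{x\in I_i}\frac{2(\psi-\lambda_i)_x(Y-\lambda_i)_x-(\psi-\lambda_i)_x^2}{2s}\Big\};\ n_{i+1}=n'\Big].
\]
Here $Y$ is fixed, and $\psi$ starts from $n$ with independent slopes of law $\mu$. Call window $i$ \emph{good} if
\begin{itemize}
\item all partial sums of $Y-\lambda_i$ in $I_i$ are bounded by $Ar^{5/2}$ in absolute value;
\item at both nodes $i$ and $i+1$, the function $\psi-\lambda_i$ is bounded by $Ar^{3/2}$ and its increment by $Ar^{1/2}$.
\end{itemize}
Goodness depends only on the slopes and the noise of that window. So different windows are good independently. By second moment bounds, we can fix $A$ so that each is good with probability at least $0.9$, for all large $r$. For given $Y$, goodness has the product form $n\in G_i$, $n'\in G_i'$.

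Let $\sqrt r\,S$ be the largest absolute partial sum of the slopes in the window. For $n\in G_i$, summation by parts shows that the exponent in $k_i$ lies between $-C(1+S)^2$ and $C(1+S)$. Condition on $n_{i+1}=n'\in G_i'$. By the local limit theorem, this event has probability of order $r^{-2}$, and the slopes in either half of the window have bounded conditional density with respect to $\mu$. Thus $S$ has bounded conditional exponential moments. Using Jensen's inequality for the lower bound, we obtain
\[
c_2r^{-2}\le k_i(n,n')\le Cr^{-2},\qquad n\in G_i,\ n'\in G_i'.
\]

\emph{Cuts.} Independently, declare each good window to be a \emph{cut} with probability $c_2r^{-2}/k_i(n_i,n_{i+1})$. The weight of a cut is $c_2r^{-2}1_{G_i}(n_i)1_{G_i'}(n_{i+1})$, which factorizes.

Let $\psi,\psi'$, with their cuts, be conditionally independent copies given $\cY$. Each of them, jointly with $\cY$, has the original law. Among $\ell$ consecutive windows, each copy has at least $2\ell/3$ good ones, except with probability exponentially small in $\ell$. So, again with exponentially small exceptional probability, there is a common cut among these windows. In particular, every segment of length $r^{1+\kappa}$ contains a common cut, outside an event of probability smaller than any power of $r$. This event is negligible below, since $|F|\le L^3$.

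At the first common cut of a given segment, exchange the parts of the two copies to its left. Then resample both paths inside the cut window, given their nodes and $\cY$. By the factorization, this operation preserves the joint conditional law on the event just described.

\emph{The estimates.} Divide the windows into segments of length of order $r^{1+\kappa}$. Exchanging at each segment in turn, we obtain a sequence of $O(L/r)$ configurations leading from $\psi$ to $\psi'$. Successive ones differ only in two adjacent segments. By Jensen's inequality and \eqref{local},
\[
\|F-\bar F\|_p\le\|F(\psi)-F(\psi')\|_p\le C(L/r)\,r^{5/2+5\kappa}\le CLr^2.
\]
For the second estimate, exchange the parts between two common cuts, one on each side of the sites on which $X$ depends. This turns $\psi$ into a configuration $\tilde\psi$, and interchanges $X$ with its value $X'$ for the second copy. Up to the negligible event,
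\[
\Cov(F,X\mid\cY)=\E[F(\psi)(X-X')\mid\cY]=\tfrac12\,\E\big[(F(\psi)-F(\tilde\psi))(X-X')\mid\cY\big].
\]
Apply \eqref{local} and H\"older's inequality.
\end{proof}

\subsection{The gradient of the slow part}

\begin{prop}\label{slow}
Uniformly in $|x|\le2L$, we have $\E[a_x(\nabla_x\bar F)^2]\le C$. For every bounded centred local function $h$, we have $\E[\tau_xh\,\nabla_x\bar F]\to0$ as $r\to\infty$, with the same uniformity.
\end{prop}

\begin{proof}
\emph{Conditional integration by parts.} Let $U$ be a current supported well inside the windows, whose components are functions of $(\eta,W)$. A change of variable in Bayes' formula gives
\begin{equation}\label{ibp}
\E\Big[\sum_yU_y\nabla_yF\,\Big|\,\cY\Big]=\Cov(F,\cD U\mid\cY),\qquad\E[\cD U\mid\cY]=0,
\end{equation}
where
\[
\cD U:=\sum_y\big(e^{-W_y-1/(2s)}\,T_{e_y}^*U_y-U_y\big),
\]
and $T_{e_y}^*$ now also replaces $W_y$ by $W_y+1/s$. Note that
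\begin{equation}\label{exp}
W_y=O_*(r^{-2}),\qquad e^{-W_y-1/(2s)}=1-W_y+O_*(r^{-4}).
\end{equation}
Let $h$ be tame, and write $h-\E h=\dv U+R$ as in Lemma \ref{flux}(a). Then $\cD U=\dv U+O_*(w^2r^{-2})$, so that
\begin{equation}\label{blind}
\E[\tau_yh\mid\cY]=\E h+O_*(r^{-1/16}),\qquad|y|\le5L/2.
\end{equation}

\emph{The choice of current.} Fix $x$ and let $b:=(1+s\Delta^2/q)^{-1}\delta_x$. Shifting the contour in its Fourier integral by a small multiple of $i/r$, we get
\[
|b_y|+r|b_y'|+r^2|\Delta b_y|\le Cr^{-1}e^{-c_3|y-x|/r}.
\]
We set $b$ to zero beyond distance $r^{1+\kappa}$ from $x$. This changes its equation by an error smaller than any power of $r$. Such errors are negligible, because $F$ and $\psi$ are polynomially bounded in every $L^k$.

By Lemma \ref{flux}(a), write $J_{-1}-1=\dv U^3+R^3$. We apply \eqref{ibp} to
\[
U:=U^b+\sum_yb_yW_y\,\tau_yU^3 .
\]
By \eqref{J}, \eqref{divUb} and \eqref{exp},
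\[
\cD U=q^{-1}\sum_y\Delta b_y\,\eta_y-\sum_yb_yW_y+X,
\]
where
\[
X=\sum_yb_y'\,\tau_yR^1+\sum_y\Delta b_y\,\tau_yR^2-\sum_yW_y\big(b_y\,\tau_yR^3+T_{e_y}^*\tilde U_y\big)+O_*(w^2r^{-4}).
\]
The first sum is $O_*(r^{-4})$. The second is $O_*(r^{-5/2}w^{-1/2})$, by Lemma \ref{flux}(b). The third is Gaussian given $\eta$, and
\[
\sum_yb_y^2\le C/r,\qquad|\tilde U|_k\le C_kr^{-3/4},\qquad\max_y\|\tilde U_y\|_k\le C_kr^{-7/4}.
\]
So it is also $O_*(r^{-5/2}w^{-1/2})$. Hence $X=O_*(r^{-5/2-1/16})$, and Lemma \ref{regen} gives
\[
\|\Cov(F,X\mid\cY)\|_p\le Cr^{5\kappa-1/16}\to0.
\]
By the choice of $b$, the other two terms of $\cD U$ add up to $\psi_x/s-\sum_yb_yY_y/s$. In the left side of \eqref{ibp}, all terms other than $b_yJ_y\nabla_yF$ contribute $O(r^{\kappa-3/4})$ in $L^p$, by \eqref{Lp}. In view of \eqref{bayes}, we have proved that
\begin{equation}\label{comm}
\Big\|\partial_x\hat F-\sum_yb_y\,\E[J_y\nabla_yF\mid\cY]\Big\|_p\to0.
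\end{equation}
In particular $\|\partial_x\hat F\|_p\le Cr^\kappa$.

\emph{The bound.} Since $\sum|b_y|\le C$, the Cauchy--Schwarz inequality and \eqref{comm} give
\[
\E[a_x(\partial_x\hat F)^2]\le o(1)+C\sum_y|b_y|\,\E\Big[\E[a_x\mid\cY]\ \E[J_y^2/a_y\mid\cY]\ a_y(\nabla_yF)^2\Big].
\]
By \eqref{blind} and \eqref{Lp}, we may replace both conditional expectations by their means, at a cost $O(r^{2\kappa-1/16})$. By \eqref{trunc}, the right side is therefore bounded.

Finally, writing a shift of $Y_x$ as a Gaussian change of measure,
\[
\nabla_x\bar F=\int_0^1\E\big[\partial_x\hat F\ e^{tW_x-t^2/(2s)}\,\big|\,\eta\big]\,dt.
\]
Thus $(\nabla_x\bar F)^2\le e^{1/s}\,\E[(\partial_x\hat F)^2\mid\eta]$, which proves the first assertion. The same formula and \eqref{blind} give
\[
\E[\tau_xh\,\nabla_x\bar F]=\E\big[\E[\tau_xh\mid\cY]\,\partial_x\hat F\big]+O(r^{\kappa-2})=O(r^{\kappa-1/16}).\qedhere
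\]
\end{proof}

\subsection{Proof of Theorem \ref{closed}}

The function $G:=F-\bar F$ is small enough to be cut off. Let $\E_j$ be the conditional expectation given $(\eta_x)_{|x|\le j}$. Fix $\ell\ge1$ such that $a$ depends only on $(\eta_x)_{|x|\le\ell}$.

For $p\ge2$, interpolation between $L^2$ and $L^\infty$ gives $\sum_j\|(\E_j-\E_{j-1})G\|_p^p\le C\|G\|_p^p$. By Lemma \ref{regen}, there is thus a $j\in[L,2L]$ with
\begin{equation}\label{pigeon}
\|(\E_j-\E_{j-\ell-1})G\|_p\le CL^{1-1/p}r^2=o(L).
\end{equation}
The function $g:=\E_jG/(2j+1)$ is bounded and local, and
\[
\xi_g=\frac1{2j+1}\sum_{|x|\le j+1}\tau_{-x}\nabla_x\E_jG.
\]
If $|x|>j-\ell$, then $\nabla_x\E_jG=\nabla_x(\E_j-\E_{j-\ell-1})G$. By \eqref{holder} and \eqref{pigeon}, these boundedly many terms contribute $o(1)$ in $L^2(a\mu)$. If $|x|\le j-\ell$, then $\E_j$ commutes with $\nabla_x$ and is an orthogonal projection in $L^2(a_x\mu)$. By \eqref{trunc} and martingale convergence,
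\[
\xi_g=\omega-\bar\omega_r+o(1)\quad\text{in }L^2(a\mu),\qquad\bar\omega_r:=\frac1{2j+1}\sum_{|x|\le j-\ell}\tau_{-x}\E_j\nabla_x\bar F.
\]
By Proposition \ref{slow}, $\bar\omega_r$ is bounded in $L^2(a\mu)$, and any weak limit $\bar\omega$ satisfies $\E[h\bar\omega]=0$ for all bounded centred local $h$. So $\bar\omega$ is constant. Since $\mathcal X$ is weakly closed, $\omega-\bar\omega\in\mathcal X$. \qed

\section{Proof of Theorem \ref{main}}\label{proof}

We treat the model with a wall. For the other case, omit all positivity constraints and take $\vartheta\equiv1$ below.

\subsection{The limit equation}

Let $\nu$ be the law of $c+\sqrt q\,(B-\int_0^1B)$, where $B$ is a Brownian motion. Let $\cO:=\{u:\min u>0\}$ and $\nu^+:=\nu(\cdot\mid\cO)$. We have $\nu(\cO)>0$ and $\nu(\min u=0)=0$, see \cite[Section 6]{Z}. For $k\ge1$ set
\[
y_k(u):=\frac{\sqrt2}{\pi k}\int_0^1u(\theta)\cos(\pi k\theta)\,d\theta,\qquad\gamma_k(\theta):=\sqrt2\sin(\pi k\theta).
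\]
The $y_k$ are orthonormal coordinates for the $H^{-1}$ metric. Under $\nu$ they are independent centred Gaussian variables with variances $q(\pi k)^{-4}$. A \emph{cylinder function} is a smooth function of finitely many $y_k$ which is bounded together with its derivatives. We write $\partial_k$ for $\partial/\partial y_k$.

We use the following result of Debussche and Zambotti \cite{DZ}, as stated in \cite[Proposition 6.1]{Z}, after a time change by $m$. The form
\[
\cE(F):=\int\sum_k(\partial_kF)^2\,d\nu^+,
\]
defined on $C^1_b$ functions of $(y_k)\in\ell^2$, is closable. For every non-negative $u_0\in L^2(0,1)$ with mean $c$, equation \eqref{spde} has a unique strong solution, and this solution is the diffusion associated with the closure of $m\cE$.

The next lemma allows us to work away from the wall. An \emph{$n$-slice} is a subset of $\cO$ obtained by fixing $(y_k)_{k>n}$. It is an open convex subset of $\R^n$.

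\begin{lemma}\label{HW}
Let $F$ be bounded and measurable. Let $\beta_k$ be functions with $\mathcal I:=\sum_k\int\beta_k^2\,d\nu^+<\infty$. Suppose that, for every $n$ and on almost every $n$-slice, $\partial_kF=\beta_k$ for $k\le n$ in the sense of distributions. Then there are cylinder functions $F_n\to F$ in $L^2(\nu^+)$ with $\cE(F_n)\le\mathcal I$. In particular $F\in D(\cE)$ and $\cE(F)\le\mathcal I$, and cylinder functions are dense in $D(\cE)$.
\end{lemma}

\begin{proof}
Let $u$ have law $\nu^+$, and set $t:=q(\pi n)^{-4}$. Let $Y_k:=y_k+\sqrt tZ_k$ for $k\le n$, with independent standard Gaussian $Z_k$. Given $Y$, the law of $u$ is a product Gaussian measure with variances at most $t$, conditioned on $\cO$.

Apply the Brascamp--Lieb inequality \cite{BL} on $n'$-slices, and let $n'\to\infty$. Since the tail $\sigma$-field is trivial, we get
\[
\Var(F\mid Y)\le t\,\E\Big[\sum_k\beta_k^2\,\Big|\,Y\Big].
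\]
For the same reason, the conditional covariance matrix of $(y_k)_{k\le n}$ is at most $t$ times the identity. The function $\hat F(Y):=\E[F\mid Y]$ has derivatives $t^{-1}\Cov(F,y_k\mid Y)$, so $|\nabla\hat F|^2\le t^{-1}\Var(F\mid Y)$. Hence $F_n:=\E[\hat F\mid u]$ is a cylinder function with $\cE(F_n)\le\mathcal I$ and $\|F-F_n\|^2_{L^2(\nu^+)}\le t\mathcal I$.
\end{proof}

\subsection{The microscopic invariant measure}

Under $\bP_N$ the slopes are independent with law $\mu$, conditioned on
\begin{equation}\label{cong}
\sum_xx\eta_x\equiv-A_N\pmod N.
\end{equation}
By \eqref{char}, the sum of $x\eta_x$ over any interval of length $N^{3/4}$ is uniform modulo $N$, up to an error $e^{-c_4N^{1/4}}$. So \eqref{cong} has probability $(1+o(1))/N$, and the slopes outside any such interval have density $1+o(1)$ with respect to $\mu$. This has the following consequences.
\begin{itemize}
\item Moment bounds for sums of local functions pass from $\mu$ to $\bP_N$, by treating the two halves of the sum separately.
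\item By Donsker's theorem, $\Phi^N$ converges in law to $\nu$ under $\bP_N$, in the uniform norm. Hence $\bP_N(\phi\ge0)\to\nu(\cO)$, and $\bP_N^+(\min\phi\le3)\to0$.
\item Let $x$ be uniform and independent of $\phi$. Under $\bP_N^+$, the triple $(\Phi^N,x/N,(\eta_{x+y})_y)$ converges in law to $\nu^+\otimes d\theta\otimes\mu$, since boundedly many slopes have a negligible effect on $\Phi^N$.
\end{itemize}

Following \cite{KS}, we say that a sequence $F_N$, bounded in $L^2(\bP_N^+)$, converges \emph{weakly} to $F\in L^2(\nu^+)$ if $\bE_N^+[F_N\Psi(\Phi^N)]\to\int F\Psi\,d\nu^+$ for all cylinder functions $\Psi$. It converges \emph{strongly} if the norms converge as well. The Dirichlet form of $(\phi_{N^4t})$ is
\[
\cE_N(F):=N^4\sum_{x=1}^{N-1}\bE_N^+\big[a_x\,1_{\{\phi(x+1)\ge1\}}(\nabla_xF)^2\big].
\]

\subsection{Convergence of the Dirichlet forms}

\begin{prop}\label{upper}
For every $F\in D(\cE)$ there are $F_N\to F$ strongly with $\limsup\cE_N(F_N)\le m\cE(F)$.
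\end{prop}

\begin{proof}
Let $F$ be a cylinder function, and let $g$ be bounded and local. Define $F_N:=F(y^N_1,y^N_2,\dots)$, where
\[
y^N_k:=y_k(\Phi^N)+N^{-5/2}\sum_x\gamma_k(x/N)\,\tau_xg
\]
and the sum is over those $x$ for which $\tau_xg$ is defined. Except at boundedly many $x$, where it is $O(N^{-5/2})$, the gradient is
\[
\nabla_xy^N_k=N^{-5/2}\big[\gamma_k(x/N)\,(1+\tau_x\xi_g)+O(1/N)\big].
\]
Taylor's formula and the law of large numbers give $\limsup\cE_N(F_N)\le\E[a(1+\xi_g)^2]\,\cE(F)$. The result follows from \eqref{mob}, Lemma \ref{HW} and a diagonal argument.
\end{proof}

\begin{prop}\label{lower}
Suppose that $F_N$ is uniformly bounded, that $F_N\to F$ weakly, and that $\cE_N(F_N)$ is bounded. Then $F\in D(\cE)$ and $m\cE(F)\le\liminf\cE_N(F_N)$.
\end{prop}

\begin{proof}
We pass to a subsequence which attains the lower limit.

\emph{The two-scale limit.} Let $\Xi^N_x:=N^{5/2}1_{\{\phi(x+1)\ge1\}}\nabla_xF_N$, so that $\cE_N(F_N)=N^{-1}\sum_x\bE_N^+[a_x(\Xi_x^N)^2]$. A diagonal extraction and the Riesz representation theorem give a function $\Xi(u,\theta,\eta)$ with
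\begin{equation}\label{lsc}
\iint\E[a\,\Xi(u,\theta,\cdot)^2]\,d\theta\,d\nu^+\le\lim\cE_N(F_N)
\end{equation}
and
\begin{equation}\label{two}
\frac1N\sum_x\gamma(x/N)\,\bE_N^+\big[\Psi_N\,\tau_xh\ \Xi^N_x\big]\longrightarrow\iint\Psi(u)\,\gamma(\theta)\,\E[h\,\Xi(u,\theta,\cdot)]\,d\theta\,d\nu^+.
\end{equation}
By approximation, \eqref{two} holds for all continuous $\gamma$, all tame $h$, and all uniformly bounded $\Psi_N$ converging strongly to $\Psi$.

On $\{\min\phi>3\}$ we have $\nabla_x\Xi^N_{x+j}=\nabla_{x+j}\Xi^N_x$. Test this identity as in \eqref{two}, with $\Psi$ a cylinder function, and move the gradients onto $\tau_xh$ by their adjoints. This is legitimate in the limit, because one jump changes $\Psi(\Phi^N)$ by $o(1)$. We find that $\Xi(u,\theta,\cdot)$ is closed for a.e.\ $(u,\theta)$. Put
\[
\beta_k(u):=\int_0^1\gamma_k(\theta)\,\E[J_0\,\Xi(u,\theta,\cdot)]\,d\theta.
\]
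Theorem \ref{closed}, \eqref{lsc} and Parseval's identity give $m\sum_k\int\beta_k^2\,d\nu^+\le\lim\cE_N(F_N)$. By Lemma \ref{HW}, it remains to prove that $\partial_kF=\beta_k$ on slices.

\emph{A cutoff at the wall.} Let $\chi$ be a cylinder function. Let $\vartheta:\R\to[0,1]$ be smooth, vanish on a neighbourhood of $(-\infty,0]$, and equal $1$ near $+\infty$. We approximate $\Psi(u):=\chi(u)\,\vartheta(\min u)$ as follows.

Let $M:=\lfloor N^{9/10}\rfloor$. For $M<i<N-M$, let $X_i$ be the average of $\phi(x)/\sqrt N$ with the weights $M^{-2}(M-|x-i|)_+$. With $\lambda:=\log^2N$, set
\[
\Psi_N:=\chi(\Phi^N)\,\vartheta\Big(-\frac1\lambda\log\sum_ie^{-\lambda X_i}\Big).
\]
Outside an event of $\bP_N$-probability smaller than any power of $N$, the argument of $\vartheta$ is $\min\Phi^N+o(1)$. Thus $\Psi_N\to\Psi$ strongly. Extend $F_N$ by zero to configurations with a negative height. The suppressed jumps then contribute nothing in the limit, since outside that event $\Psi_N$ vanishes wherever they occur.

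\emph{Integration by parts.} Let $\gamma$ be smooth, with $\gamma(0)=0$ and $\gamma=0$ on $[2/3,1]$. Set $b_x:=\gamma(x/N)$ for $0\le x\le N$, and $b_x:=0$ otherwise. Adjoin an independent dummy slope $\eta_0$ of law $\mu$. Let $U=bJ+\tilde U$ be the current \eqref{Ub} with $w=\lfloor N^{1/8}\rfloor$, but without the term $x=0$ in the sum involving $U^2$. It uses only genuine jumps $x\ge1$, which preserve \eqref{cong}. Moreover $\max_x\|\tilde U_x\|_p\le C_pN^{-3/4}$ for all $p$. As in \eqref{divUb},
\[
N^{3/2}\dv U=\frac1{q\sqrt N}\sum_{x\ge1}\gamma''(x/N)\,\eta_x+N^{3/2}b_1f+o(1)\qquad\text{in }L^2.
\]
The term containing $f$ vanishes when we integrate over $\eta_0$. By the product rule,
\begin{multline}\label{macro}
N^{3/2}\sum_x\bE_N[\Psi_NU_x\nabla_xF_N]=N^{3/2}\,\bE_N[F_N\Psi_N\dv U]\\
+N^{3/2}\sum_x\bE_N\big[F_N\,(T_{e_x}^*U_x)\,(T_{-e_x}\Psi_N-\Psi_N)\big].
\end{multline}
On the left, $\tilde U$ contributes $O(N^{-3/4})$, and \eqref{two} applies to the rest.

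For the last sum, we expand $\Psi_N$ in the linear statistics $y_j$ and $X_i$. The gradient of $\Psi_N$ in these variables is bounded in $\ell^1$, and its second derivatives have absolute sum $O(\lambda)$. Since $|\nabla_xX_i|\le N^{-1/2}M^{-2}$, the second-order terms contribute $O(\lambda N^{3/2}M^{-4})=o(1)$. For the first-order terms, recall that $T_{e_x}^*U_x=b_xJ_{x-1}+T_{e_x}^*\tilde U_x$. In every $L^p$,
\begin{align*}
N^{3/2}\sum_x(T_{e_x}^*U_x)\,\nabla_xy_j&=\langle\gamma,\gamma_j\rangle+o(1),\\
N^{3/2}\sum_x(T_{e_x}^*U_x)\,\nabla_xX_i&=\gamma'(i/N)+O\big(M/N+NM^{-3/2}+N^{1/4}M^{-1}\big).
\end{align*}
The three errors come from the variation of $\gamma'$, the fluctuations of $J$, and $\tilde U$. They are negative powers of $N$, so their maximum over $i$ also tends to zero.

Divide \eqref{macro} by $\bP_N(\phi\ge0)$ and let $N\to\infty$. We obtain
\begin{multline}\label{limitibp}
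\bigg|\int\vartheta(\min u)\Big\{\chi\int_0^1\gamma\,\E[J_0\Xi]\,d\theta-\frac{F\chi}q\int_0^1\gamma''\,du+F\sum_j\langle\gamma,\gamma_j\rangle\,\partial_j\chi\Big\}\,d\nu^+\bigg|\\
\le C\int|\chi|\,|\vartheta'(\min u)|\,d\nu^+,
\end{multline}
with $C$ independent of $\chi$ and $\vartheta$.

By reflection, the same holds if $\gamma(1)=0$ and $\gamma=0$ on $[0,1/3]$. Indeed $V(-\,\cdot)$ satisfies our assumptions. Moreover the current $J$ is unchanged, up to orientation: the weight $J_xe^{-\cH_N}$ of a jump is the Boltzmann weight of the configuration with the jumping particle removed. A partition of unity now gives \eqref{limitibp} for $\gamma=\gamma_k$. In that case the expression in braces is
\[
\chi\beta_k+F\big(\partial_k\chi-q^{-1}(\pi k)^4y_k\chi\big).
\]

\emph{Restriction to slices.} Let $n\ge k$. Take for $\chi$ the product of $\chi_1\in C_c^\infty(\R^n)$ and an arbitrary cylinder function of $(y_j)_{j>n}$. It follows that \eqref{limitibp} holds on almost every $n$-slice, simultaneously for countable dense families of $\chi_1$ and $\vartheta$. If $\chi_1$ has compact support in the slice, choose $\vartheta$ such that $\vartheta(\min u)=1$ and $\vartheta'(\min u)=0$ on this support. The right side then vanishes. What remains is the Gaussian integration by parts formula which states that $\partial_kF=\beta_k$.
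\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

Let $\mathcal L_N$ and $\mathcal L$ be the generators of $\cE_N$ and $m\cE$, and let $\Psi$ be a cylinder function. The function $F_N:=(1-\mathcal L_N)^{-1}\Psi(\Phi^N)$ is uniformly bounded and minimizes $\cE_N(F)+\|F-\Psi(\Phi^N)\|^2$. By Propositions \ref{upper} and \ref{lower}, every weak limit point minimizes $m\cE(F)+\|F-\Psi\|^2$, and the minimal values converge. Each of the two terms is lower semicontinuous, so each converges. Hence $F_N\to(1-\mathcal L)^{-1}\Psi$ strongly.

Being contractions, the resolvents therefore preserve strong convergence. So do the semigroups, since $e^{-tx}$ is a uniform limit on $[0,\infty)$ of polynomials in $(1+x)^{-1}$. So does multiplication by a cylinder function. By the Markov property, for cylinder functions $\Psi_i$ and times $t_i\geq0$, the uniformly bounded functions
\begin{equation}\label{fdd}
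\phi_0\mapsto\bE\Big[\prod_i\Psi_i(\Phi^N_{t_i})\,\Big|\,\phi_0\Big]
\end{equation}
converge strongly to the corresponding functions for \eqref{spde}.

The entropy bound makes the initial densities uniformly integrable. In particular the law of $u_0$ is absolutely continuous with respect to $\nu^+$. Approximating the limit of \eqref{fdd} by cylinder functions, we see that the expectations of \eqref{fdd} converge. The laws of $\Phi^N_t$ are tight in $L^2(0,1)$, again by uniform integrability. This proves convergence of the finite-dimensional distributions.

It remains to prove tightness in time. By uniform integrability, we may assume that the process is stationary. For $h\in C^1([0,1])$, reversibility gives
\[
\langle\Phi^N_t-\Phi^N_0,h\rangle=\tfrac12\,\mathcal M_t+\tfrac12\,(\hat{\mathcal M}_{T-t}-\hat{\mathcal M}_T),
\]
where $\mathcal M$ and $\hat{\mathcal M}$ are the Dynkin martingales of the process and of its time reversal. Their jumps are $O(N^{-5/2})$. The time derivatives of their predictable quadratic variations are bounded by $C/N$ times the sum of the unscaled jump rates. By (R) and \eqref{holder}, this quantity is bounded in every $L^p$. Both martingales are therefore tight with continuous limits, and the proof is complete. \qed

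\end{document}
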